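# Principalization on foliated manifolds by blowing up smooth centres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every coherent ideal on a foliated manifold can be principalized by a functorial sequence of ordinary blow-ups whose centres are smooth, globally defined and admissible for the foliation. There is no restriction on the dimension, the rank or the singularities of the foliation. In this generality, earlier results needed either local blow-ups or weighted blow-ups of orbifolds.

## 1. Introduction

Let $X$ be a real or complex analytic manifold, or a smooth variety over a field of characteristic zero. Let $E$ be an ordered simple normal crossings (snc) divisor, and let $\Theta_E$ be the sheaf of vector fields tangent to $E$. A *distribution* is a coherent subsheaf $F\subset\Theta_E$ closed under the Lie bracket. An ideal is *monomial* if it is locally generated by one monomial in the equations of $E$.

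A *centre* is a closed, nowhere dense submanifold $C$ having normal crossings with $E$. Divisors are allowed as centres. The blow-up $\sigma:X'\to X$ carries the divisor $E'$, which consists of the strict transform of $E$ followed by $\sigma^{-1}(C)$.

Vector fields tangent to $C$ lift to $X'$. For a sheaf $G$ of such fields, $\sigma^*G$ denotes the sheaf generated by the lifts. The *controlled transform* of $F$ is the distribution
$$F'=\sigma^*F_C,\qquad F_C=\{\xi\in F:\ \xi(I_C)\subset I_C\}.$$
The *strict transform* is the saturation of $F'$ in $\Theta_{E'}$.

The centre $C$ is *$F$-admissible* if the map $F|_C\to N_C$ to the normal bundle has locally constant rank. This is Belotto da Silva's condition [B1, Definition 4.1], written there in terms of minors. (He requires constant rank. To arrange this, blow up the parts of $C$ of different ranks one after another.)

Problem 1.1 of [B1] asks for a principalization of an ideal $I$ by blow-ups that preserves the class of singularities of $F$. Admissible blow-ups preserve the main classes of interest, but the centres of the classical algorithms need not be admissible.

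### Previous results

* Belotto da Silva solved the problem by admissible blow-ups when $F$ has rank one or $I$ is $F$-invariant [B2], [B1, Lemma 7.1].
* In general, the main theorems of [B1] (Theorems 1.3 and 1.6) give finitely many sequences of admissible *local* blow-ups. Their centres may leave $V(I)$. It is remarked there that the algorithm can be globalized if $\dim X\le3$.
* Abramovich, Belotto da Silva, Temkin and Włodarczyk proved global functorial principalization for every $F$, in the algebraic and complex analytic settings [ABTW, Theorem 1.2.1]. They use *weighted* blow-ups, which produce orbifolds, or cobordant blow-ups, which raise the dimension.

To my knowledge, [ABTW] is the strongest previous result. Removing the orbifold structure afterwards does not produce a sequence of admissible blow-ups of $X$.

### New results

A sequence of blow-ups is *invariant* under a sheaf of vector fields if these fields are tangent to the first centre, their lifts are tangent to the second, and so on.

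**Theorem A.** *Let $F^1\subset\dots\subset F^m$ be distributions on $(X,E)$, and let $I$ be a coherent ideal with nonzero stalks. In the analytic case, replace $X$ by a small neighbourhood of any given compact subset. There is a finite sequence of ordinary blow-ups*
$$(X_n,E_n)\to\dots\to(X_0,E_0)=(X,E)$$
*with smooth centres $C_j\subset X_j$ such that:*

1. *$I\mathcal O_{X_n}$ is monomial;*
2. *each $C_j$ lies over $V(I)$ and is admissible for the controlled transform of every $F^a$;*
3. *the sequence is invariant under all local vector fields in $F^1$ that preserve $I$;*
4. *the construction commutes with smooth morphisms.*

The theorem is new already for $m=1$. On a noncompact analytic manifold, (4) glues the sequences into a proper morphism that is a finite composite of admissible blow-ups over each relatively compact open set.

**Corollary B.** *Let $\mathcal C$ be a class of triples $(X,E,F)$, with $F$ saturated in $\Theta_E$, such that:*

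* *(a) $\mathcal C$ is stable under restriction to open sets and under strict transform by admissible blow-ups;*
* *(b) for members of $\mathcal C$ and $F$-invariant centres, the strict transform equals $\sigma^*F$.*

*If $(X,E,F)\in\mathcal C$, then along the sequence of Theorem A the controlled transforms of $F$ are its strict transforms, and they all belong to $\mathcal C$. This applies to:*

* *(i) $\mathcal K$-monomial distributions on real or complex manifolds [B1, Definition 3.1];*
* *(ii) log smooth distributions, that is, involutive subbundles of $\Theta_E$;*
* *(iii) log canonical locally free foliations on complex manifolds.*

This solves Problem 1.1 of [B1] for these classes in all dimensions. Case (i) is the global, functorial form of [B1, Theorem 1.3]. The general statement is the global form of [B1, Theorem 1.6], with log canonicity replaced by (b), the one property for which it is used there [B1, Lemma 7.3].

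**Corollary C.** *Let $X$ be algebraic and let $Z\not\subset E$ be an irreducible closed subvariety of positive codimension. There is a sequence of $F$-admissible blow-ups, which is an isomorphism at the generic point of $Z$, after which the strict transform of $Z$ is an admissible centre. If $F|_Z\to N_Z$ is generically surjective, the corresponding map for the transforms is surjective everywhere.*

Unlike [ABTW], we make no claim about strict transforms of arbitrary distributions.

### Method

The order of $I$ along $F$ can increase under admissible blow-ups [B1, Example 1.8]. We let it increase, and compare orders only before and after principalizing an auxiliary ideal $J$. This ideal comes with more infinitesimal symmetries than $I$, and the main induction is on the number of symmetries still missing. When $J$ has been principalized compatibly with its symmetries, their lifts force the order of $I$ to drop.

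The chain of derivative ideals and the use of its invariant closure come from [B1, B2]. The ideal $J$ is a variant of Włodarczyk's homogenized ideal [W], and its symmetry is Kollár's MC-invariance [K, Chapter 3]. Gluing through disjoint unions also follows [K].

## 2. Conventions and the classical theorem

In the algebraic case, points are closed points. A *cover* $U\to X$ is the disjoint union of a finite open covering.

In the analytic case we work with germs of manifolds along compact sets $K$. Points are points of $K$, morphisms respect the compact sets, and a blow-up is a germ along the preimage of $K$. A cover is the disjoint union of the germs along finitely many compact subsets of $K$ whose relative interiors cover $K$.

Let $f:Y\to X$ be smooth. For a sheaf $G$ of vector fields, $f^{-1}G$ is generated by the vertical fields and the local lifts of sections of $G$. We always pull back vector fields along smooth morphisms in this way. A construction *commutes with smooth morphisms* if the sequence assigned to the pulled-back data is the pulled-back sequence with its empty blow-ups deleted. Empty members of divisors are ignored. If $f$ is surjective, nothing is deleted.

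A smooth morphism is, up to étale maps, locally a projection. Hence controlled transforms commute with smooth pullback. Being a centre, admissibility, invariance and monomiality are preserved by smooth pullback, and can be checked after a surjective one.

The only resolution theorem we use is the following.

**Classical principalization.** *To each $(X,E,I)$, where $I$ has nonzero stalks, one can assign a sequence of blow-ups of centres lying over $V(I)$ that makes $I$ monomial. The assignment commutes with smooth morphisms. The sequence is invariant under all local fields in $\Theta_E$ that preserve $I$.*

The first two assertions are [BM, Theorem 1.3] for the marked ideal $(X,X,E,I,1)$. They hold in both settings [BM, §1]. The last is a standard consequence; compare [B1, Lemma 7.1]. In the analytic case, the flow of such a field consists of local automorphisms of $(X,E,I)$, so it preserves the successive centres. The algebraic case follows because the algorithm commutes with field extensions and, over $\mathbb C$, with analytification.

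We regard this as the case $m=0$ of Theorem A, with the convention $F^{m+1}=\Theta_E$. **In §§3–5 we fix $m\ge1$, assume Theorem A for $m-1$ on all manifolds, and write $F=F^1$.** All transforms of distributions in these sections are controlled.

## 3. Frames

**Definition.** A *frame* on $(X,E,F)$ is a pair $(H,G)$, where $H=(H_1,\dots,H_k)$ is a list of smooth hypersurfaces and $G\subset F$ is a coherent submodule, with the following property. Whenever $p\in H_i$ and $x_i$ is a local equation of $H_i$, there is $\partial_i\in F_p$ such that
$$\partial_i x_i\text{ is a unit},\qquad \partial_i\text{ is tangent to }H_j\ (j\ne i),\qquad x_i\partial_i\in G_p. \tag{1}$$

In local arguments at $p$, the index $i$ runs over the hypersurfaces through $p$. Since the $\partial_i$ are tangent to $E$, the divisor $E+H$ is snc. Put
$$D=F\cap\Theta_{E+H}.$$
For $\xi\in F_p$, the field $\xi-\sum_i(\xi x_i/\partial_ix_i)\partial_i$ is tangent to $H$. Thus
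$$F_p=D_p+\sum_i\mathcal O_p\partial_i. \tag{2}$$
The *complexity* of the frame at $p$ is
$$c(p)=\dim\operatorname{coker}\big((G\cap D)_p\to\Theta_{E+H}\otimes k(p)\big).$$
Smooth pullback preserves frames and complexity.

**Lemma 1.** *Let $\sigma:X'\to X$ blow up a $G$-invariant centre $C$. Let $H'$ be the strict transform of $H$, and put $G'=\sigma^*G$.*

* *(a) $(H',G')$ is a frame on $(X',E',F')$, and $c(p')\le c(\sigma(p'))$ for all $p'$.*
* *(b) If $C$ is also $D$-invariant, then $C$ is $F$-admissible, and $D':=F'\cap\Theta_{E'+H'}$ equals $\sigma^*D$.*

*Proof.* We may assume $p=\sigma(p')\in C$. Let $A=\{i:x_i\in I_{C,p}\}$. The field $x_i\partial_i$ preserves the prime ideal $I_{C,p}$. Hence $\partial_i$ preserves it for $i\notin A$.

Choose $e\in I_{C,p}$ generating $I_C\mathcal O_{p'}$, and set
$$(x_i',\partial_i')=\begin{cases}(x_i/e,\ e\partial_i)&i\in A,\\ (x_i,\ \partial_i)&i\notin A.\end{cases}$$
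Then $x_i'$ is an equation of $H_i'$ at $p'$, possibly a unit. The field $\partial_i'$ is the lift of a field in $F_C$ tangent to $H_j$ for $j\ne i$. So it lies in $F'$ and is tangent to these $H_j'$. Also $x_i'\partial_i'=x_i\partial_i\in G'$. For $i\in A$,
$$\partial_i'x_i'=\partial_ix_i-x_i'\,\partial_ie,$$
which is a unit if $p'\in H_i'$. This proves (1) on $X'$.

Logarithmic forms pull back to logarithmic forms. Dually, there is a map $\Theta_{E'+H'}\to\Theta_{E+H}\otimes\mathcal O_{X'}$ sending each lifted field to the original one. Therefore sections of $G\cap D$ that are independent in $\Theta_{E+H}\otimes k(p)$ lift to sections of $G'\cap D'$ that are independent in $\Theta_{E'+H'}\otimes k(p')$. This proves (a).

Suppose $C$ is $D$-invariant. By (2), the image of $F$ in $N_C$ is spanned near $p$ by the $\partial_i$ with $i\in A$. These are independent in $N_C$, because $(\partial_ix_j)_{i,j\in A}$ is invertible. So $C$ is admissible, and
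$$(F_C)_p=D_p+\sum_{i\notin A}\mathcal O_p\partial_i+\sum_{i\in A}I_{C,p}\,\partial_i .$$
Thus every element of $F'_{p'}$ has the form $\eta+\sum g_i\partial_i'$ with $\eta\in\sigma^*D$. If it is tangent to $H'$, then $x_i'$ divides $g_i$ for every $i$. Since $x_i'\partial_i'\in\sigma^*D$, we get $D'\subset\sigma^*D$. The reverse inclusion is clear. ∎

For a coherent ideal $A$, define
$$\Delta A=\text{the smallest $G$-invariant ideal containing $A$ and $D(A)$}.$$
It is obtained from $A+D(A)$ by repeatedly adjoining $G$-derivatives. This chain stabilizes in each stalk. Equality of two consecutive terms spreads to a neighbourhood and then persists. So $\Delta A$ is coherent and can be computed on stalks. By the same argument and compactness, the chain $A\subset\Delta A\subset\Delta^2A\subset\cdots$ is stationary.

The operator $\Delta$ commutes with smooth pullback. Since $G,D\subset\Theta_E$, we have
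$$\Delta(MA)=M\,\Delta A\qquad\text{for every monomial ideal }M. \tag{3}$$

The next lemma provides hypersurfaces of maximal contact, although $G$ need not be tangent to $H$.

**Lemma 2.** *Let $T$ be a $G$-invariant ideal with $\Delta T=\mathcal O_X$, and let $p\in V(T)$. Then $\xi t$ is a unit for some $\xi\in D_p$ and $t\in T_p$.*

*Proof.* Work in $\mathcal O_p$, and suppose $D(T)\subset\mathfrak m_p$. Let $B=\{i:x_i\in T\}$ and $r=|B|$. Since $x_i\partial_i(T)\subset T$, we have $\partial_i(T)\subset\mathfrak m_p$ for $i\notin B$. By (2), every matrix $(\xi_at_b)$ with $\xi_a\in F$ and $t_b\in T$ has rank at most $r$ at $p$.

Let $\Gamma$ be the ideal generated by $T$ and the determinants of all such matrices of size $r+1$. Then $\Gamma\subset\mathfrak m_p$. For $\gamma\in G$,
$$\gamma(\xi_at_b)=[\gamma,\xi_a]t_b+\xi_a(\gamma t_b),\qquad [\gamma,\xi_a]\in F,\quad\gamma t_b\in T.$$
So the $\gamma$-derivative of such a determinant is a sum of determinants of the same kind, each with one row or one column replaced. Hence $\Gamma$ is $G$-invariant.

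Let $\xi\in D$ and $t\in T$. Take the fields $\partial_i$ $(i\in B)$ and $\xi$, and the functions $x_j$ $(j\in B)$ and $t$. The entries $\xi x_j$, and $\partial_ix_j$ for $i\neq j$, lie in $(x_j)\subset T$. So modulo $T$ the determinant equals $(\xi t)\prod_{i\in B}\partial_ix_i$. Hence $\xi t\in\Gamma$.

It follows that $\Delta T\subset\Gamma\subset\mathfrak m_p$, a contradiction. ∎

By Lemma 1, a $G$-invariant sequence $Y\to X$ carries the frame to a frame $(H_Y,G_Y)$. We write $D_Y$ and $\Delta_Y$ for the associated objects.

**Lemma 3.** *Let $T$ be a $G$-invariant ideal, and let $Y\to X$ be a sequence invariant under $G+TD$. Then for every ideal $I$ and every $i\ge0$,*
$$(T^i\Delta^iI)\,\mathcal O_Y\subset\Delta_Y^i(I\mathcal O_Y).$$

*Proof.* At each stage, the lifts of the fields in $TD$ belong to the transform of $F$ and are tangent to the transform of $H$. So they lie in $D_Y$.

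The case $i=0$ is trivial. Assume the inclusion for $i$, and fix $p'\in Y$ over $p$. The ideal
$$\mathfrak a=\{f\in\mathcal O_p:\ T^{i+1}f\subset\Delta_Y^{i+1}(I\mathcal O_Y)_{p'}\}$$
contains $\Delta^iI$. It is $G$-invariant, because $T$ is $G$-invariant and $\Delta_Y^{i+1}(I\mathcal O_Y)$ is $G_Y$-invariant. For $t_0,\dots,t_i\in T$, $\xi\in D$ and $f\in\Delta^iI$,
$$t_0\cdots t_i\,\xi f=(t_0\xi)(t_1\cdots t_if)-t_0\,\xi(t_1\cdots t_i)\,f.$$
The first term on the right lies in $D_Y(\Delta_Y^i(I\mathcal O_Y))$. The second lies in $T^i\Delta^iI$. Hence $\xi f\in\mathfrak a$, and so $\Delta^{i+1}I\subset\mathfrak a$. ∎

## 4. Lowering the complexity

A *datum* consists of $(X,E)$, distributions $F=F^1\subset\dots\subset F^m$, a frame $(H,G)$, and a $G$-invariant coherent ideal $I$ with nonzero stalks. Its *complexity* is the maximum of $c(p)$ over $p\in V(I)$, or $-1$ if $V(I)$ is empty.

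A *solution* of a datum is a $G$-invariant sequence of blow-ups satisfying (1) and (2) of Theorem A. We prove the following by induction on $c$.

> **P($c$).** One can assign a solution to every datum of complexity at most $c$, in a way that commutes with smooth morphisms.

For $c=-1$, take the empty sequence. Now let $c\ge0$ and assume P($c-1$).

In this section we fix a datum of complexity at most $c$ and an integer $b\ge1$ such that $\Delta^bI=\mathcal O_X$. Put
$$T=\Delta^{b-1}I,\qquad J=\sum_{i=0}^{b-1}T^i\Delta^iI,\qquad G^+=G+TD.$$
The last summand of $J$ is $T^b$, and $I+T^b\subset J\subset T$. Hence $V(J)=V(T)\subset V(I)$.

The ideal $J$ is $G^+$-invariant. Indeed, each summand is $G$-invariant, and
$$(TD)(T^i\Delta^iI)\subset T^i\Delta^iI+T^{i+1}\Delta^{i+1}I.$$
For $i=b-1$, the last term is $T^b\subset J$.

### The space of maximal contacts

A *presentation* $(U,t)$ is a cover $U\to X$ on which $D$ has finitely many global generators, together with generators $t=(t_1,\dots,t_N)$ of $T$ on $U$. On $U\times\mathbb A^N$, with coordinates $s_j$ on the second factor, put
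$$y=s_1t_1+\dots+s_Nt_N.$$
Let $W$ be the open set where $\xi y\neq0$ for some field $\xi$ in the pullback of $D$. Recall that this pullback contains the fields $\partial/\partial s_j$. Let $q:W\to U$ be the projection.

If $p\notin V(T)$, the fibre $W_p$ is all of $\mathbb A^N$. If $p\in V(T)$, it is the complement of the linear subspace
$$\Big\{s:\ \sum_js_j(\xi t_j)(p)=0\ \text{ for all }\xi\in D_p\Big\},$$
which is proper by Lemma 2. So $q$ is smooth and surjective.

In the analytic case we must also choose a compact subset of $W$. Let $K$ be the compact set of $U$, let $\xi_1,\dots,\xi_l$ generate $D$ on $U$, and put
$$Q_p(s)=\sum_a\Big|\sum_js_j(\xi_at_j)(p)\Big|^2,$$
$$L_\varepsilon=\Big\{(p,s):\ p\in K,\ |s|\le1/\varepsilon,\ Q_p(s)+\sum_j|t_j(p)|^2\ge\varepsilon\Big\}.$$
Every compact subset of $q^{-1}(K)$ lies in some $L_\varepsilon$, and $L_\varepsilon\to K$ is onto for small $\varepsilon$. We take the germ of $W$ along such an $L_\varepsilon$.

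Without decreasing $Q_p$, a point of a fibre of $L_\varepsilon$ can be moved radially to the sphere $|s|=1/\varepsilon$, and then along a great circle to a multiple of a fixed top eigenvector of $Q_p$. So these fibres are connected in the complex case, and connected modulo $s\mapsto-s$ in the real case.

Pull all objects back to $W$, keeping their names. Let $H^+$ be $H$ followed by the smooth hypersurface $\{y=0\}$.

**Lemma 4.** *On $W$, the pair $(H^+,G^+)$ and the ideal $J$ define a datum of complexity at most $c-1$.*

*Proof.* Where $y\ne0$, the old fields $\partial_i$ satisfy (1). Let $w$ be a point with $y(w)=0$, and choose $\partial\in D_w$ with $\partial y=1$. For a field $\xi$, put
$$\xi^+=\xi-(\xi y)\partial,$$
so that $\xi^+y=0$. Since $y\in T$ and $T$ is $G$-invariant,
$$\xi\in G\ \Longrightarrow\ \xi y\in T\ \text{ and }\ \xi^+\in G^+. \tag{4}$$

The field $\partial$ satisfies (1) for the new hypersurface, since it is tangent to $H$ and $y\partial\in TD$. The field $\partial_i^+$ satisfies (1) for $H_i$. Indeed, it kills $y$ and is tangent to $H_j$ for $j\ne i$. Moreover $\partial_i^+x_i\equiv\partial_ix_i \pmod{x_i}$, and $x_i\partial_i^+=(x_i\partial_i)^+\in G^+$. So we have a frame.

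Now let $w\in V(J)=V(T)$. Then $y(w)=0$, and $w$ lies over $V(I)$. Choose $\delta_1,\dots,\delta_\rho\in(G\cap D)_w$ that are independent in $\Theta_{E+H}\otimes k(w)$, with $\rho\ge\dim_wW-c$. The fields
$$\delta_1^+,\dots,\delta_\rho^+,\ y\partial$$
lie in $G^+\cap\Theta_{E+H^+}$.

Consider a linear relation among them in $\Theta_{E+H^+}\otimes k(w)$. Pairing with $dy/y$ shows that the coefficient of $y\partial$ is zero. By (4), $\delta_a^+$ and $\delta_a$ have the same image in $\Theta_{E+H}\otimes k(w)$, so the other coefficients are zero too. The new complexity at $w$ is therefore at most $c-1$. ∎

### Descent

**Lemma 5.** *There is a $G^+$-invariant sequence $Y\to X$ that makes $J$ monomial, whose centres lie over $V(J)$ and are admissible for the transforms of all the $F^a$. For fixed $b$, it commutes with smooth morphisms.*

*Proof.* By Lemma 4 and P($c-1$), the datum on $W$ has an assigned solution. We descend it to $U$ and then to $X$.

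*Descent to $U$.* On $W$, the sheaf $G^+$ contains all vertical fields. So the first centre $\widetilde C$ is tangent to every $\partial/\partial s_j$. We claim that $\widetilde C=q^{-1}(C)$ for a unique closed submanifold $C\subset U$.

In the algebraic case, each fibre of $q$ is a nonempty open subset of an affine space in characteristic zero. An ideal on it that is stable under all derivations is zero or the unit ideal. So $\widetilde C$ is a union of fibres. Since $q$ is open and surjective, $C=q(\widetilde C)$ is closed. Give it the reduced structure. Since $q$ is smooth, $q^{-1}(C)=\widetilde C$ as schemes, and $C$ is smooth.

In the analytic case, near each $(p,s)\in L_\varepsilon$ the centre is the preimage of a germ of submanifold at $p$, possibly empty. This germ is locally constant in $s$. It is unchanged by $s\mapsto-s$, which is an automorphism of the datum. By the connectedness proved above, it depends only on $p$. Since $L_\varepsilon\to K$ is proper, the germs at all points near $p$ are induced by one submanifold. They therefore define a germ $C$ along $K$.

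The blow-up of $W$ along $\widetilde C$ is $W\times_U\operatorname{Bl}_CU$. Its fibres over $\operatorname{Bl}_CU$ are of the same kind, and its vertical fields are generated by the lifts of the $\partial/\partial s_j$. So the argument repeats. The whole solution is thus the pullback of a unique sequence $S(U,t)$ on $U$.

By §2, $S(U,t)$ is $G^+$-invariant, makes $J$ monomial, and has admissible centres over $V(J)$. By uniqueness and the functoriality in P($c-1$), it is independent of $\varepsilon$ and commutes with smooth base change of $(U,t)$.

*Independence of $t$.* Let $t'$ be another system of generators on $U$. After refining the cover, write $t'_l=\sum_ja_{lj}t_j$. The map
$$\lambda(p,s,s')=\Big(p,\ \big(s_j+\textstyle\sum_la_{lj}(p)s'_l\big)_j\Big)$$
is a smooth surjection over $U$. It pulls back the function $y$ of the system $t$ to the function $y$ of the concatenated system $(t,t')$. Hence it pulls back the open set $W$ and the datum for $t$ to those for $(t,t')$. By P($c-1$), we get $S(U,t)=S(U,(t,t'))$. By symmetry, $S(U,t)=S(U,t')$.

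*Descent to $X$.* Both projections $U\times_XU\to U$ are surjective. So the two pullbacks of $S(U,t)$ are, without any deletion, the sequences defined by the two pullbacks of $t$. We have just shown that these agree term by term. Hence the centres glue successively to a sequence on $X$.

Passing to a common refinement shows that this sequence is independent of the presentation. Pulling back a presentation shows that it commutes with smooth morphisms. ∎

**Lemma 6.** *Let $Y\to X$ be the sequence of Lemma 5, and put $M=J\mathcal O_Y$. Then $I\mathcal O_Y=MI'$, where $I'$ and the frame $(H_Y,G_Y)$ define a datum of complexity at most $c$, and*
$$\Delta_Y^{b-1}I'=\mathcal O_Y.$$

*Proof.* The factorization exists because $I\subset J$ and $M$ is invertible. Both $I\mathcal O_Y$ and $M$ are $G_Y$-invariant, so $I'$ is too. The set $V(I')$ lies over $V(I)$, so Lemma 1(a) bounds the complexity. By Lemma 3 and (3),
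$$M=\sum_{i=0}^{b-1}(T^i\Delta^iI)\mathcal O_Y\ \subset\ \Delta_Y^{b-1}(I\mathcal O_Y)=M\,\Delta_Y^{b-1}I'.$$
Cancel $M$. ∎

We call the passage from $(X,I)$ to $(Y,I')$ *round $b$*. If already $\Delta^{b-1}I=\mathcal O_X$, then $J=\mathcal O_X$ and the round does nothing.

## 5. Proof of Theorem A

We first complete the proof of P($c$). Take any datum of complexity at most $c$.

**Step 1: making the order finite.** Choose $b$ with $\Delta^bI=\Delta^{b+1}I$, and call this ideal $I^\infty$. It contains $I$, and it is invariant under $D+G\subset F^2$.

Apply Theorem A for the shorter chain $F^2\subset\dots\subset F^m$ to $I^\infty$. For $m=1$ this is classical principalization. We obtain a $(D+G)$-invariant sequence $Y\to X$ such that $M=I^\infty\mathcal O_Y$ is monomial. Its centres lie over $V(I)$ and are admissible for the transforms of $F^2,\dots,F^m$.

Now apply Lemma 1(b) successively. At each stage, the sheaf $D$ of the transformed frame is generated by the lifts of the original $D$. The next centre is therefore invariant under it, and hence admissible for the transform of $F$.

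Write $I\mathcal O_Y=MI'$. As in Lemma 6, $I'$ defines a datum of complexity at most $c$. Lemma 3 with $T=\mathcal O_X$, together with (3), gives $M\subset M\Delta_Y^bI'$. So $\Delta_Y^bI'=\mathcal O_Y$.

**Step 2: lowering the order.** Perform rounds $b,b-1,\dots,1$. By Lemma 6, each round supplies the hypothesis of the next, and the last leaves the unit ideal. Monomial ideals stay monomial under blow-up. So the total transform of $I$ is a product of monomial ideals. All centres are $G$-invariant, admissible and lie over $V(I)$. We have constructed a solution.

**Functoriality.** Increasing $b$ only inserts rounds that do nothing. The ideal $I^\infty$, the sequence of Step 1 and each round commute with smooth morphisms. Hence so does the solution. This proves P($c$).

The recipe is the same for every $c$. So, by induction, the assignment for $c$ extends the one for $c-1$, and we have a single functorial assignment on all data.

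To obtain Theorem A for $m$, take $H$ empty and
$$G=\{\xi\in F:\ \xi(I)\subset I\}=\ker\big(F\to\mathcal Hom(I,\mathcal O_X/I)\big).$$
This sheaf is coherent and commutes with smooth pullback. The resulting datum has complexity at most $\dim X$, and its solution satisfies (1)–(4). This completes the induction on $m$. ∎

## 6. Proofs of the corollaries

### Proof of Corollary B

Let $C$ be any $F$-admissible centre, and let $r$ be the rank of $F|_C\to N_C$ near $p\in C$. Shrinking $X$, choose $x_1,\dots,x_r\in I_C$ and $\partial_1,\dots,\partial_r\in F$ with $\partial_ix_j=\delta_{ij}$. Put $H_i=\{x_i=0\}$ and $D=F\cap\Theta_{E+H}$. Then $(H,D)$ is a frame.

The $dx_i$ are independent modulo the differentials of the equations of $E$. So the $x_i$ can be included in coordinates adapted to $C$ and $E$, and $C$ has normal crossings with $E+H$.

The centre $C$ is $D$-invariant. Indeed, since the rank is constant, the image of $\xi\in D$ in $N_C$ has the form $\sum g_i\partial_i$, and $g_i=(\xi x_i)|_C=0$. Lemma 1 now gives $D'=\sigma^*D$.

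The argument for (2) shows that $\Theta_E=\Theta_{E+H}+F$, and likewise on $X'$. Therefore
$$\Theta_E/F\cong\Theta_{E+H}/D,\qquad \Theta_{E'}/F'\cong\Theta_{E'+H'}/\sigma^*D. \tag{5}$$

Suppose $(X,E,F)\in\mathcal C$. Blowing up the divisors $H_1,\dots,H_r$ in turn is admissible, and the strict transform is $(X,E+H,D)$. This triple lies in $\mathcal C$ by (a). By (b), $\sigma^*D$ is saturated. By (5), $F'$ is saturated, so it is the strict transform. It lies in $\mathcal C$ by (a). Induction along the sequence proves the first assertion.

It remains to check the three classes.

*Log smooth distributions.* By (5), $D$ is a subbundle of $\Theta_{E+H}$. Independent logarithmic fields have independent lifts, as in Lemma 1(a). So $\sigma^*D$ is a subbundle of $\Theta_{E'+H'}$. By (5), $F'$ is a subbundle of $\Theta_{E'}$. This gives both (a) and (b).

In the other two cases $F$ is locally free, and so is $\sigma^*F$ for an invariant centre. A locally free subsheaf of $\Theta_{E'}$ that is saturated outside codimension two is saturated. So it suffices to check (b) at general points of the exceptional divisor, after complexifying in the real case.

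*Monomial distributions.* Here $F$ is saturated and, in suitable local coordinates $(u,w)$ with $E\subset\{u_1\cdots u_k=0\}$, it has a basis consisting of all the $\partial_{w_j}$ and some fields $\sum_j\alpha_{ij}u_j\partial_{u_j}$ with $\alpha_{ij}\in\mathcal K$. Property (a) is [B1, Lemma 3.6 and Proposition 4.4].

By [B1, Lemma 4.5], these coordinates can be chosen so that a given admissible centre is a coordinate subspace. An invariant centre is then a stratum of $B=\{u_1\cdots u_k=0\}$. Since $F$ is a subbundle of $\Theta_B$, the sheaf $\sigma^*F$ is a subbundle of $\Theta_{B'}$, where $B'$ is the reduced total transform of $B$. At general points of the exceptional divisor, $B'=E'$. This proves (b).

*Log canonical locally free foliations.* Belotto da Silva and Spicer proved that this class is local and is preserved by blow-ups of aligned centres [BS, Proposition 2.3, §1.3 and Theorem 6.5]. "Aligned" is the term of [ABTW] for admissible centres and their weighted analogues. This gives (a).

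For (b), the determinant of the inclusion of $\sigma^*F$ in the strict transform vanishes to some order $a\ge0$ along a given exceptional component. The log discrepancy of that component is $-a$ [BS, §2.6]. Log canonicity forces $a=0$. ∎

### Proof of Corollary C

Apply Theorem A to $I_Z$. At the generic point of $Z$, this ideal is proper and $E$ is empty. So some centre contains a point over that generic point. Let $C_j$ be the first such centre.

Then $X_j\to X$ is an isomorphism near the generic point of $Z$. Since $C_j$ lies over $Z$, the strict transform $Z_j$ is a connected component of $C_j$. Hence $Z_j$ is an admissible centre. The rank of $F_j|_{Z_j}\to N_{Z_j}$ is constant, so generic surjectivity implies surjectivity everywhere. ∎
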